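# The Price of Exact Dominant-Strategy Truthfulness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can an approximately truthful multi-item auction be made exactly dominant-strategy truthful at little cost? We show that it can, but that the cost vanishes very slowly. For $n$ independent additive bidders and $m$ items, every auction with expected ex post regret $\varepsilon$ can be made exactly truthful while losing $O(nm^{3/2}/\sqrt{\log\log(1/\varepsilon)})$ revenue and welfare. The double logarithm is necessary: no bound polynomial in $n$ and $m$ can decay faster than a power of $1/\log\log(1/\varepsilon)$. Even with two bidders, two items and independent values, the loss can be $\Omega(1/\log(1/\varepsilon))$. These results answer a question of Conitzer, Feng, Parkes and Sodomka positively, and two open problems of Gonczarowski and Weinberg negatively.

## 1. Introduction

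Auctions obtained by discretization, sampling or neural networks are usually only approximately truthful. One therefore wants to know whether their revenue can be matched by an exactly truthful auction.

### Previous results

For *Bayesian* incentive compatibility (BIC), the answer is known. An $\varepsilon$-BIC auction can be made BIC with revenue loss $O(n\sqrt{m\varepsilon})$ [DW12, RW15, COVZ21]. Conitzer, Feng, Parkes and Sodomka [CFPS20] lose no welfare and at most $\varepsilon\sum_i|T_i|$ revenue, where $T_i$ is bidder $i$'s type set.

For *dominant-strategy* incentive compatibility (DSIC), a loss of order $\sqrt\varepsilon$ is known for one bidder, by discounting prices (see [RJW21]). It is also known for one item, where optimal BIC and DSIC revenues coincide [Mye81]. For several bidders and several items, the following questions were posed.

- Can an auction with small expected ex post regret be made DSIC with negligible revenue loss, even for non-uniform distributions? [CFPS20, concluding section]
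- Is the optimal $\varepsilon$-DSIC revenue within $\mathrm{poly}(\varepsilon)$ of the optimal DSIC revenue, even for additive bidders? Can such a transformation be carried out from polynomially many samples? [GW21, Open Problems 2 and 3]

Expected ex post regret is the quantity that RegretNet [DFN+19] is trained to make small. Jiang, Parkes and Wang [JPW26] recently certified that RegretNet's revenue can exceed the DSIC optimum. GemNet [WJP24] obtains exact truthfulness by adjusting learned menus. To our knowledge, there was neither a vanishing distribution-free upper bound on the cost of exact truthfulness nor a lower bound excluding $\mathrm{poly}(\varepsilon)$.

### Model

There are $n$ additive bidders and $m$ items. Bidder $i$'s value vector $v_i\in[0,1]^m$ is drawn from $D_i$, independently across bidders. Values within one bidder may be correlated. Write $D=\prod_iD_i$.

A mechanism is defined on a product of type sets carrying $D$. It specifies allocation probabilities $x_i(v)\in[0,1]^m$ with $\sum_i x_{ij}(v)\le1$, and payments $p_i(v)\ge0$. All mechanisms are measurable and individually rational (IR): $v_i\cdot x_i(v)\ge p_i(v)$. Bidder $i$'s regret is
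$$r_i(v)=\sup_b\,[v_i\cdot x_i(b,v_{-i})-p_i(b,v_{-i})]-[v_i\cdot x_i(v)-p_i(v)].$$
The mechanism is *$\varepsilon$-DSIC* if $r_i\le\varepsilon$ everywhere for all $i$, and *DSIC* if this holds with $\varepsilon=0$. It has *expected regret at most $\varepsilon$* if $\mathbb E r_i\le\varepsilon$ for all $i$. Revenue and welfare are expectations under truthful reports. Let $\mathrm{OPT}_\varepsilon$ be the supremum revenue of $\varepsilon$-DSIC mechanisms.

### Results

**Theorem 1.** Let $0<\varepsilon<1/16$. For every $D$ and every mechanism with expected regret at most $\varepsilon$, there is a DSIC mechanism on all of $([0,1]^m)^n$ whose revenue and welfare are each lower by at most
$$O\!\left(\frac{n\,m^{3/2}}{\sqrt{\log\log(1/\varepsilon)}}\right).$$

**Theorem 2.** For every integer $L\ge2$ there is an instance with two bidders, two items and four independent values, each taking at most $L+2$ values, in which
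$$\mathrm{OPT}_{2^{-L}}-\mathrm{OPT}_0\ge\frac1{16000\,L}.$$

**Theorem 3.** There is a constant $C$ such that, for every sufficiently small $\varepsilon$, some instance with four bidders and at most $(\log\log(1/\varepsilon))^C$ items has
$$\mathrm{OPT}_\varepsilon-\mathrm{OPT}_0\ge(\log\log(1/\varepsilon))^{-C}.$$

Theorem 1 answers the question of [CFPS20]. Theorem 2 refutes both problems of [GW21], even when the distribution is fully known. It also rules out any DSIC bound of the form $\mathrm{poly}(\sum_i|T_i|)\,\varepsilon^c$.

Theorems 1 and 3 determine the rate up to the exponent. Among guarantees of the form $\mathrm{poly}(n,m)f(\varepsilon)$, the best possible has
$$f(\varepsilon)=(\log\log(1/\varepsilon))^{-\Theta(1)}.$$
Thus, to guarantee loss $\eta$, it is sufficient and in general necessary that the regret be doubly exponentially small in a power of $nm/\eta$.

### Two standard facts

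Adding two incentive constraints of a DSIC mechanism gives *monotonicity*:
$$(v_i'-v_i)\cdot\big(x_i(v_i',v_{-i})-x_i(v_i,v_{-i})\big)\ge0.\tag{1}$$

An $\varepsilon$-DSIC mechanism on finite type sets extends to the whole cube. If exactly one bidder reports outside his type set, let him choose from his menu or take nothing, and give the others nothing. If several do, allocate nothing. We therefore describe our examples only on their supports.

## 2. Proof of Theorem 1

We resample the bids at $L$ different scales and average the resulting allocations. Each resampling preserves $D$, as in [HL10], and so preserves revenue. We show that the average is pointwise close to the gradient of a convex function, and such gradients are truthful allocation rules [Roc87]. The main device is to let each scale correct the error left by the coarser scales, in the manner of Blackwell approachability [Bla56].

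Fix an integer $L\ge1$ and put
$$\delta_1=\frac1{12C_1nm^4L^2},\qquad \delta_{k+1}=\delta_k^3,$$
where $C_1\ge1$ is an absolute constant chosen in Lemma 5. Assume $\varepsilon\le\delta_L^{5nm}$. We prove a loss of $O(nm^{3/2}/\sqrt L)$ and choose $L$ at the end.

### Resampling

Fix a smooth even function $\varphi\ge0$ that vanishes outside $(-1,1)$ and satisfies $\sum_{c\in\mathbb Z}\varphi(t-c)=1$. It has integral 1.

At scale $k$, give each *cell* $c\in\mathbb Z^m$ the weight function $\varphi_c(z)=\prod_j\varphi(z_j/\delta_k-c_j)$. Its *mass* for bidder $i$ is $\int\varphi_c\,dD_i$. To resample a report $v_i$, choose $c$ with probability $\varphi_c(v_i)$. Then draw $s_i$ from the distribution proportional to $\varphi_cD_i$, or from $D_i$ if the mass is zero. Do this independently across bidders. If $v\sim D$, then $s\sim D$.

Call a cell *light* if its mass is below $\delta_k^{2m+2}$. At most $\delta_k^{-2m}$ cells have nonzero weight on the cube, so a report drawn from $D_i$ selects a light cell with probability at most $\delta_k^2$.

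Call a report *good* if, for every $k\le L$, it selects a light cell at scale $k$ with probability at most $\delta_k$. A profile is good if all its reports are. By Markov's inequality, a random profile is good except with probability $2n\delta_1$.

Fix $i$ and $v_{-i}$. For $z\in\mathbb R^m$ define
$$u(z,s_{-i})=\max\Big\{0,\ \sup_b\,[z\cdot x_i(b,s_{-i})-p_i(b,s_{-i})]\Big\}.$$
With $s$ resampled from $(z,v_{-i})$ at scale $k$, put
$$y_k(z)=\mathbb E\,x_i(s),\qquad q_k(z)=\mathbb E\,p_i(s),\qquad u_k(z)=\mathbb E\,u(z,s_{-i}).$$
The law of $s_{-i}$ does not depend on $z$. Hence $u_k$ is convex and nonnegative, its subgradients lie in $[0,1]^m$, and
$$u_k(z')\ge z'\cdot y_k(z)-q_k(z)\quad\text{for all }z,z'.\tag2$$
If $(z,v_{-i})$ is good, we also have
$$u_k(z)\le z\cdot y_k(z)-q_k(z)+5nm\delta_k.\tag3$$

To prove (3), consider $u(z,s_{-i})-z\cdot x_i(s)+p_i(s)$. It is at most $2m$, and also at most $r_i(s)+\|z-s_i\|_1$. Some selected cell is light with probability at most $n\delta_k$. Conditional on any choice of cells that are not light, we have $\|z-s_i\|_1\le2m\delta_k$, and $s$ has density at most $\delta_k^{-(2m+2)n}$ with respect to $D$. The conditional expected regret is then at most $\delta_k$. Summing these contributions gives (3).

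### Correcting across scales

Let $\tilde u_k(z)=\mathbb E\,u_k(z+\delta_k\zeta)$, where $\zeta$ has independent coordinates of density $\varphi$. This function is smooth and convex, its gradient lies in $[0,1]^m$, and $u_k\le\tilde u_k\le u_k+m\delta_k$.

Set $t_k=12n\delta_k$ and $R_0=0$. Define recursively
$$w_k(z)=z+t_kR_{k-1}(z),\qquad a_k(z)=\nabla\tilde u_k(w_k(z)),\qquad R_k=R_{k-1}+y_k-a_k.$$
Note that $\|R_k\|_\infty\le k$ everywhere. A bar will denote an average over $k=1,\dots,L$, so $\bar y-\bar a=R_L/L$.

**Lemma 4.** If $(z,v_{-i})$ is good, then $\|R_L(z)\|_2\le\sqrt{2mL}$.

*Proof.* Suppress the argument $z$. By (2) and (3),
$$\tilde u_k(w_k)\ge u_k(z)-5nm\delta_k+t_kR_{k-1}\cdot y_k.$$
By convexity,
$$\tilde u_k(w_k)\le u_k(z)+m\delta_k+t_kR_{k-1}\cdot a_k.$$
Thus $R_{k-1}\cdot(y_k-a_k)\le m/2$. Since $\|y_k-a_k\|_2^2\le m$, we get $\|R_k\|_2^2\le\|R_{k-1}\|_2^2+2m$. ∎

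Put $\theta=L^{-2}$ and
$$U(z)=\frac1L\sum_{k=1}^L\tilde u_k(w_k(z))+\theta\sum_j\Big(\frac{z_j^2}2+z_j\Big).$$

**Lemma 5.** The function $U$ is convex, and $\bar a\le\nabla U\le\bar a+3\theta$ coordinatewise on the cube.

*Proof.* For $r=1,2$, the order-$r$ partial derivatives of each component of $y_k$ and $\nabla\tilde u_k$ are $O(\delta_k^{-r})$, with absolute constants. This follows by differentiating the product weights and the product density.

We show by induction that all first and second partials of $R_k$ have absolute value at most $B_k=C_1m^2\delta_k^{-2}$, with $B_0=0$. Our choice of scales gives
$$t_kB_{k-1}\le12C_1nm^2\delta_1=\theta/m^2.$$
So the first and second partials of $w_k$ are bounded by 2. By the chain rule, those of $y_k-a_k$ are bounded by $C_0m^2\delta_k^{-2}$ for an absolute constant $C_0\ge1$. Taking $C_1=2C_0$ completes the induction, because $B_{k-1}\le B_k/2$.

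The gradient of $\tilde u_k\circ w_k$ is $a_k+t_k(DR_{k-1})^{\mathsf T}a_k$, which is within $\theta$ of $a_k$ in each coordinate. Its Hessian is
$$(Dw_k)^{\mathsf T}\,\nabla^2\tilde u_k(w_k)\,Dw_k+t_k\sum_j a_{k,j}\nabla^2R_{k-1,j}.$$
The first term is positive semidefinite, and the second has operator norm at most $m^2t_kB_{k-1}\le\theta$. The last term of $U$ has Hessian $\theta I$ and partial derivatives in $[\theta,2\theta]$ on the cube. Both claims follow. ∎

### The mechanism

Let $\kappa=\sqrt{2m/L}+3\theta$ and $\lambda=1+n\kappa$. If some other bidder's report is not good, bidder $i$ receives and pays nothing. Otherwise he receives $\nabla U(v_i)/\lambda$ and pays
$$\big(v_i\cdot\nabla U(v_i)-U(v_i)+U(0)\big)/\lambda.$$

The function $U$ depends only on $i$ and $v_{-i}$, and it is convex and nondecreasing on the cube. So the mechanism is DSIC and IR, with nonnegative payments.

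At a good profile, Lemmas 4 and 5 give $\|\nabla U-\bar y\|_\infty\le\kappa$ for every bidder. The bidders' allocations $\bar y$ are jointly feasible, so division by $\lambda$ ensures feasibility. At any other profile, at most one bidder is served, and he receives at most $(1+3\theta)/\lambda\le1$ of each item.

On the cube we have $\tilde u_k(w_k(z))\le u_k(z)+m\delta_k+mLt_k$, and $U(0)\ge0$. Together with (3), this shows that at a good profile, before division by $\lambda$:

- bidder $i$'s value is at least $v_i\cdot\bar y-m\kappa$;
- his payment is at least $\bar q-O(m\kappa)$.

Summed over bidders, the expectation of $\bar q$ is the original revenue. That of $v_i\cdot\bar y$ is within $2nm\delta_1$ of the original welfare. Total payment and total value never exceed $m$ in a feasible IR mechanism. Hence profiles that are not good cost at most $2nm\delta_1$, and division by $\lambda$ costs at most $nm\kappa$. Both losses are therefore $O(nm\kappa)=O(nm^{3/2}/\sqrt L)$.

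Finally, for $L\ge nm$ we have $\log(\delta_L^{-5nm})\le e^{C_2L}$ for an absolute constant $C_2$. Take $L=\lfloor\log\log(1/\varepsilon)/C_2\rfloor$. If this is less than $nm$, the claimed bound is $\Omega(m)$ and is trivial. This proves Theorem 1. ∎

The construction also shows that exactly DSIC auctions are learnable.

**Corollary 6.** From $\exp\exp(O(n^2m^3/\eta^2))$ samples of $D$, one can produce a DSIC mechanism whose revenue, in expectation over the samples, is at least $\mathrm{OPT}_0-\eta$.

*Proof.* Let $\hat D$ be the product of the bidders' empirical distributions. The revenue of a fixed mechanism on $\hat D$ is unbiased, so $\mathbb E\,\mathrm{OPT}_0(\hat D)\ge\mathrm{OPT}_0(D)$. Apply the construction to an optimal DSIC mechanism for $\hat D$, with $L=\Theta(n^2m^3/\eta^2)$.

The revenue analysis uses the distribution of reports only through the distributions of the selected cells. With $\lceil\delta_L^{-2m-4}\rceil$ samples, each of these is estimated within expected total variation distance $\delta_L^2$. Replacing reports from $\hat D$ by reports from $D$ thus adds only $O(nm\delta_1)$ to the expected loss. ∎

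## 3. Proof of Theorem 2

We use values in $[0,6]$ and divide by 6 at the end. Put $s=1/(165L)$ and $\varepsilon=2^{-L}s$.

Bidder 2's values are independent and uniform on $\{4,6\}$. Call his types the *states*
$$O=(4,4),\quad A=(4,6),\quad B=(6,4),\quad H=(6,6).$$
Bidder 1 values item $j$ at $3+s-d_j$, where $d_1,d_2$ are independent. Each $d_j$ equals each of $0,\varepsilon,s$ with probability $1/4$. It equals each of $2\varepsilon,4\varepsilon,\dots,2^{L-1}\varepsilon$ with probability $1/(4(L-1))$. We identify his type with $d=(d_1,d_2)$.

### An $\varepsilon$-DSIC mechanism

Call $d$ *top* if $d_1,d_2\le\varepsilon$. This has probability $1/4$.

- In state $O$, bidder 1 buys both items for 6.
- In the other states, if $d$ is not top, bidder 2 buys both items for 10.
- In the other states, if $d$ is top, bidder 2 buys each item he values at 6, for 6. Bidder 1 buys any remaining item for $3+s-\varepsilon$.

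Bidder 2 has no regret, and bidder 1 has regret at most $\varepsilon$. The revenue is
$$9+(s-\varepsilon)/8\ge9+3s/32.$$

### Every DSIC mechanism earns at most $9+s/32$

Fix $d$. Let $x^\sigma$ and $y^\sigma$ be the allocations of bidders 1 and 2 in state $\sigma$, and let $|\cdot|$ denote the sum of coordinates.

Bidder 2's utilities in $A$ and $B$ are at least $2y_2^O$ and $2y_1^O$, since he could report $O$. His utility in $H$ is at least $2\max(y_1^A,y_2^B)$. So his four payments sum to at most
$$2|y^O|+6(|y^H|+y_2^A+y_1^B)+4y_1^A+4y_2^B-2\max(y_1^A,y_2^B).$$
This expression is increasing in $y$. Substituting $y\le1-x$ bounds it by $36-3\sum_\sigma|x^\sigma|-\pi(d)$, where
$$\pi(d)=(2-|x^O|)+3(|x^H|+x_2^A+x_1^B)+|x_1^A-x_2^B|\ge0.$$
Let $u^\sigma$ be bidder 1's utility, and put $a=(s-d_1,s-d_2)$ and $g^\sigma=a\cdot x^\sigma-u^\sigma$. He pays $3|x^\sigma|+g^\sigma$. Therefore
$$4\,\mathrm{Rev}\le36+\mathbb E\Big[\sum_\sigma g^\sigma-\pi\Big].\tag4$$

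Call the types $(t,0)$ and $(0,t)$ with $t>0$ *axis types*. Let $\Pi$ be the sum of $\pi$ over the axis types and $(s,s)$. Each of these types has probability at least $1/(16L)$, so $\Pi\le16L\,\mathbb E\pi$.

Give each $d\ne0$ a successor $d'$ as follows.

- If $d_1\ge d_2$, let $d'=(0,\min(2d_1,s))$. Then $|d_2-d_2'|\le2d_1$, and monotonicity in state $A$ gives $x_1^A(d)\le x_1^A(d')+\frac23(\pi(d)+\pi(d'))$.
- Otherwise let $d'=(\min(2d_2,s),0)$. Monotonicity in state $B$ gives the same inequality for $x_2^B$.

Since $|x_1^A-x_2^B|\le\pi$, in both cases
$$x_1^A(d)\le x_1^A(d')+\tfrac53(\pi(d)+\pi(d')).$$
Successors lead from $d$ to $(s,0)$ through distinct axis types. Hence
$$x_1^A(d)\le x_1^A(s,0)+2\pi(d)+4\Pi.$$
Type $d$ could report $(s,0)$, so for $d\ne0$,
$$g^A(d)\le a_1\big(x_1^A(d)-x_1^A(s,0)\big)+s\,x_2^A(d)+s\,x_2^A(s,0)\le s\big(\tfrac73\pi(d)+\tfrac{13}3\Pi\big).$$
By symmetry the same bound holds for $g^B$. For $d=0$, IR gives these two bounds with $s$ added to each.

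For every $d$, IR gives $g^H\le s\pi(d)/3$, and the option of reporting $(s,s)$ gives $g^O\le s\Pi$. As $\Pr[d=0]=1/16$,
$$\mathbb E\sum_\sigma g^\sigma\le s/8+s(5\,\mathbb E\pi+10\Pi)\le s/8+\mathbb E\pi.$$
By (4), the revenue is at most $9+s/32$. After division by 6, the gap is at least $s/96\ge1/(16000L)$. ∎

## 4. Proof of Theorem 3

In Section 3, a chain of incentive constraints changes scale by a constant factor at each step. We now build a chain that squares the scale every constant number of steps. We first show that we may work with an arbitrary polytope of outcomes.

### 4.1 From polytopes to additive auctions

An *environment* has an outcome set
$$\mathcal P=\{z\in[0,1]^q: g_r(z)\le0,\ r=1,\dots,r_0\}$$
that contains 0. Each $g_r$ is affine, and the absolute values of its coefficients, including the constant, sum to at most 4. Three agents have independent, finitely supported types $t_i\in[0,1]^q$ and values $t_i\cdot z$.

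A *relaxed mechanism* gives each agent his own copy $z^i(t)\in[0,1]^q$ of the outcome and a real payment. It must be DSIC and IR for each agent with respect to his own copy. It also has errors $e_i(t_{-i})\ge0$ such that, at every profile,
$$g_r(z^i)\le e_i,\qquad \|z^i-z^j\|_\infty\le e_i+e_j.$$
It is important that $e_i$ does not depend on $t_i$. Write $e=e_1+e_2+e_3$.

**Lemma 7.** Suppose an environment has an $\varepsilon$-DSIC, IR mechanism with nonnegative payments and revenue $R^*$. Suppose also that every relaxed mechanism has revenue at most $R^*-\gamma+\Lambda\,\mathbb Ee$, where $0<\gamma\le1\le\Lambda$. Put $G=r_0+4q$. Then some auction instance with four bidders and $O(G)$ items has
$$\mathrm{OPT}_\varepsilon-\mathrm{OPT}_0=\Omega\big((\gamma/(G\Lambda))^3\big).$$

*Proof.* We add rare types that earn information rent whenever a constraint is violated.

**Items.** For each coordinate $k$ and each ordered pair $i\ne j$ in $\{1,2,3\}$, create a *shared* item $(k,i,j)$. We implement an outcome $z$ by giving a fraction $z_k$ of this item to $i$ and the rest to $j$.

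For an allocation $x$ to bidder $i$, put $z(x)_k=x_{(k,i,i+1)}$, with bidder indices modulo 3. Bidder $i$ has $G$ affine *tests*:
$$g_r(z(x)),\qquad z(x)_k-x_{(k,i,j)},\qquad 1-z(x)_k-x_{(k,j,i)}.$$
All tests are nonpositive when a point of $\mathcal P$ is implemented. Conversely, suppose each bidder $i$'s tests are at most $e_i$. Then the supply constraints give $\|z(x_i)-z(x_j)\|_\infty\le e_i+e_j$.

Each of the three bidders also has private items, worthless to the others: an *anchor* $o$, and one *token* per test. Bidder 4 has a single type, which values each shared item at 1. A bidder's *net* value or payment is his value or payment minus the total amount of shared items he receives. By bidder 4's IR, revenue is at most $6q$ plus the net payments of bidders 1, 2 and 3.

**Types.** Put
$$\beta=\frac{\gamma}{400G\Lambda},\qquad R=\frac\beta4,\qquad\tau=\frac{\beta R}{8G\Lambda}.$$
Bidder $i\le3$ has three kinds of type.

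- With probability $\beta/2$ he is the *floor*, who values the shared items and his anchor at 1, and everything else at 0.
- With probability $1-\beta$ he is *ordinary*. Draw $t_i$ from the environment. Add to the floor's values $R$ on the anchor and $\tau t_{ik}$ on each item $(k,i,i+1)$.
- For each test $f(x)=a\cdot x+a_0$, with probability $\beta/(2G)$ he is the *guard* of $f$. Add to the floor's values $Ra/4$ on the shared items, $Ra_0/4$ on the anchor, and $2R$ on the token of $f$.

The guard's largest possible net value, $W_f$, lies in $[1+R,1+3R]$. Put
$$B_i=1-\frac\beta2+\frac{\beta}{2G}\sum_fW_f\le1+\tfrac32\beta R.$$

**An $\varepsilon$-DSIC auction.** If either of the other two bidders among 1, 2, 3 is not ordinary, bidder $i$ buys all his private items for 1. Otherwise he is treated as follows.

- An ordinary type gets the anchor and his part of the given mechanism's outcome, at net price $1+\tau p_i(t)$.
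- The floor gets the anchor and his part of the outcome 0, at net price 1.
- The guard of $f$ gets the anchor, its token and the shared items with positive coefficient in $f$, at net price $W_f$.

Bidder 4 buys what remains of the shared items at price 1 per unit. This allocation is feasible.

In the three-case menu, an ordinary type has utility at least $R$. He gains at most $\tau\varepsilon$ from another ordinary report. He obtains $R$ from the floor's option and at most $\tau q\le R$ from a guard's. The floor and the guards have utility 0. They gain nothing from ordinary or floor options, because tests are nonpositive and $p_i\ge0$. They gain nothing from another guard's option, whose net price is at least $1+R$. So the auction is $\varepsilon$-DSIC, and its revenue is at least
$$6q+\sum_iB_i+\tau(1-\beta)^3R^*-9\beta^2R.\tag5$$

**DSIC auctions.** Fix $i\le3$ and the other bids. Let $o^*$ be the floor's probability of receiving the anchor. An ordinary type $t$ has utility $u(t)\ge Ro^*$. Define $p'(t)$ by
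$$u(t)=Ro^*+\tau\big(t\cdot z(x(t))-p'(t)\big).$$
Then $(z(x(t)),p'(t))$ is truthful and IR in the environment, so $p'\le q$. The net payment of $t$ is at most $1+R(1-o^*)+\tau p'(t)$.

The guard of $f$ can report any ordinary $t$. With $x=x(t)$, his utility satisfies
$$u_f\ge Ro^*+\tfrac R4(a\cdot x+a_0x_o)-Rx_o-\tau q\ge\tfrac R4f(x)-R(1-o^*)-\tau q,$$
where we used $a_0\le4$. Let $e_i$ be the largest value of any test on any ordinary type's allocation, or 0 if that is negative. Then
$$\tfrac R4e_i\le R(1-o^*)+\sum_fu_f+\tau q.$$
The floor's net payment is at most $o^*$, and a guard's is at most $W_f-u_f$. So bidder $i$'s expected net payment is at most
$$B_i+(1-\beta)\tau\,\mathbb Ep'-R(1-o^*)-\frac\beta{2G}\sum_fu_f\ \le\ B_i+\tau\big[(1-\beta)\mathbb Ep'-\Lambda e_i+\beta q\big].$$

On ordinary profiles we have constructed a relaxed mechanism. The other two bidders fail to be both ordinary with probability at most $2\beta$, and there we use $p'\le q$. By hypothesis, the total revenue is at most
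$$6q+\sum_iB_i+\tau\big[(1-\beta)^3(R^*-\gamma)+9\beta q\big].$$
Since $9\beta^2R=72\beta G\Lambda\tau$, this is below (5) by at least $\tau\gamma/4$. Dividing all values by 2 puts them in $[0,1]$. ∎

### 4.2 The environment

Agents 1 and 2 are *players*, and agent 3 is the *helper*. The players' values encode data, and certain outcome coordinates, called *signals*, indicate that their data agree.

Monotonicity will force a signal to stay on while the data are erased step by step. Most steps increase the scale of the values. One step reduces it sharply by using up part of the data, and a Reed–Solomon code replenishes the data. At the end the players' types are independent, so a truthful mechanism must keep the signal on with noticeable probability, which is costly. An approximately truthful mechanism can switch it off at the last, tiny step.

Let $L$ be the least multiple of 12 with $2^{-2^{L/12}}\le\varepsilon$. We may assume $L$ is large. Let $d$ be the least power of 2 with $d\ge100L$, and put
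$$K_k=d^{\,2^{\lfloor(k-1)/12\rfloor}}\quad(k\le L+1),\qquad N_k=K_k^{30}/K_{k+1}\ge K_k^{28}\quad(k\le L).$$
Parameters $0<\rho\le\sigma\le1/4$ will be chosen at the end.

**Labels and words.** A *color* is a pair $J=(\alpha,\beta)\in\mathbb F_d^2$. Its *line* is the set of colors $\{(j,\alpha j+\beta):j\in\mathbb F_d\}$. A level-$k$ *label* is an element of $\mathcal L_k=\mathbb F_d^2\times\mathbb F_{K_k}$, and its first component is its color. We regard $\mathbb F_d$ as a subfield of $\mathbb F_{K_k}$.

Fix a bijection $(i,y)\mapsto f_{i,y}$ from $\{0,\dots,N_k-1\}\times\mathbb F_{K_{k+1}}$ to the polynomials of degree less than 30 over $\mathbb F_{K_k}$. For $\ell=((\alpha,\beta),y)\in\mathcal L_{k+1}$, the *word* $W_k(i,\ell)$ consists of the $d$ labels
$$\big((j,\alpha j+\beta),\,f_{i,y}(j)\big)\in\mathcal L_k,\qquad j\in\mathbb F_d.$$
Words of distinct pairs $(i,\ell)$ share at most 29 labels.

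A *seed* consists of independent uniform choices of $\ell_{L+1}\in\mathcal L_{L+1}$ and, for each $k\le L$, of $i_k\in\{0,\dots,N_k-1\}$ and $j_k\in\mathbb F_d$. Working backwards, let $\ell_k$ be the label with index $j_k$ in $W_k(i_k,\ell_{k+1})$. Each $\ell_k$ is uniform on $\mathcal L_k$. Let $J_k$ be its color.

**Registers.** In round $k$, the *leader* is player 1 if $k$ is odd and player 2 otherwise. The other player is the *follower*. Define scales by $\rho_{P,1}=\rho d^{-50}$ and
$$\rho_{P,k+1}=\begin{cases}K_k^{-16}\rho_{P,k}&\text{if player }P\text{ leads round }k,\\ K_k^{7}\rho_{P,k}&\text{otherwise.}\end{cases}$$
Twelve rounds with the same $K$ multiply both scales by $K^{-54}$. By induction, $\rho_{P,k}\le\rho K_k^{-50}$ whenever $k\equiv1\pmod{12}$. Hence
$$\rho_{P,k}\le\rho K_k^{-43}\quad\text{for all }k.\tag6$$

A *register* of $P$ is an outcome coordinate valued only by $P$. It *stores* an integer $n$ if $P$'s value for it is $n$ times its *unit*. Player $P$ has:

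- a label register for each $k\le L+1$, with unit $\rho_{P,k}$;
- a word register $(k,J)$ for each $k\le L$ and each color $J$, with unit $K_k^4\rho_{P,k}$;
- a position register for each round $k\le L$ that he leads, with unit $K_k^7\rho_{P,k}$.

Number labels and field elements from 1, reserving 0 for "erased". A word is stored by putting $y$ in register $(k,J)$ for each of its labels $(J,y)$, and 0 in the other word registers. A position $(i,\ell)$, where $\ell$ is a level-$(k+1)$ label or 0, is stored as $i(|\mathcal L_{k+1}|+1)+\ell$.

**Other coordinates and constraints.** The signals are $X_{k,J},Y_{k,J}$ for $k\le L+1$ and $Z_{k,J},V_{k,J}$ for $k\le L$. The remaining coordinates are $b$, $c$, $a_J$, $\xi_J$, and $S_{P,\ell}$ for $P\in\{1,2\}$ and $\ell\in\mathcal L_1$. The constraints, for all applicable indices, are
$$a_J+b\le1,\quad S_{P,\ell}+b\le1,\quad S_{1,\ell}+S_{2,\ell}\le1+\xi_{\mathrm{color}(\ell)},\quad c+Y_{L+1,J}\le1,\tag7$$
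$$X_{1,J}\ge\xi_J+b-1,\qquad Y_{k,J}\ge X_{k,J},\qquad X_{k+1,J}\ge V_{k,J}\ge Z_{k,J},\tag8$$
$$Z_{k,J}\ge\frac1d\sum_{J'\in\mathrm{line}(J)}Y_{k,J'}-\frac{29}d.\tag9$$
There are $d^{O(1)}$ coordinates and constraints, and they meet the requirements of Section 4.1.

**The players' types.** Given a seed, round $k\le L$ consists of the following five moves. Here $K=K_k$ and $P$ is the mover.

| Move | Mover | Signal | Register change | Height |
|---|---|---|---|---|
| 1 | leader | $Y_{k,J_k}$ | erase label $k$ | $K^4\rho_{P,k}/2$ |
| 2 | follower | $Y_{k,J_k}$ | erase label $k$ | $K^4\rho_{P,k}/2$ |
| 3 | leader | $Z_{k,J_{k+1}}$ | erase word $k$ | $K^7\rho_{P,k}/2$ |
| 4 | follower | $V_{k,J_{k+1}}$ | erase word $k$ | $K^7\rho_{P,k}/2$ |
| 5 | leader | $X_{k+1,J_{k+1}}$ | set position $k$ to $(i_k,0)$ | $K^{-16}\rho_{P,k}/2$ |

Round $L+1$ consists of moves 1 and 2 only.

In the *full type* of $P$, his registers store the labels $\ell_k$, the words $W_k(i_k,\ell_{k+1})$ and the positions $(i_k,\ell_{k+1})$. He values every $X_{1,J}$ at $\rho_{P,1}/2$. For each of his moves, he values the listed signal at 0, and the same signal in every other color at the move's height. All his other values are 0.

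Making a move changes the registers as listed and raises his value for the listed signal to the height. After the move, these signal values no longer reveal the color.

The registers and moves of round $k$ contribute values summing to at most $2K_k^{40}\rho_{P,k}\le2\rho K_k^{-3}$, by (6). So each of these types has values summing to at most $\rho$, and rounds $k\ge61$ contribute at most $\rho d^{-95}$.

The *source type* of $P$ is obtained from the full type by three changes:

- Value $S_{P,\ell_1}$ at $\sigma$.
- Value $X_{1,J_1}$ at 0.
- Set to 0 all values contributed by rounds $k\ge61$, except for label register 61 and word register $(61,J_{61})$.

The source type depends only on $\ell_{61}$ and $(i_k,j_k)_{k\le60}$. These are jointly uniform on a set of size $d^{O(1)}$.

A seed thus gives each player a list of $O(L)$ types: source, full, and the type after each of his moves. His type distribution is a uniform entry of this list for a random seed. The two players use independent seeds.

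**The helper's types.** There are three kinds.

- Type $\mathsf A$, with probability $1/3$, values each $\xi_J$ at $1/(4d^2)$ and $c$ at $\sigma$.
- Type $\mathsf B$, with probability $1/3$, is $\mathsf A$ plus value 1 for $b$.
- Type $\mathsf H_J$, with probability $1/(3d^2)$ for each color $J$, is $\mathsf B$ plus value 1 for $a_J$ and an additional $1/2$ for $\xi_J$.

Let $\pi_P$ be the probability that $P$ has a source type, and define the benchmark
$$\mathcal W=\tfrac{11}{12}+\sigma+\tfrac23\sigma(\pi_1+\pi_2).$$
Say that the players *match in color $J$* if both have source types with the same first label, of color $J$.

### 4.3 An approximately truthful mechanism

**Lemma 8.** The environment has an $\varepsilon$-DSIC, IR mechanism with nonnegative payments and revenue at least $\mathcal W-\sigma/K_{L+1}$.

*Proof.* Let $\chi_J$ indicate a match in color $J$. Coordinates not mentioned are 0.

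When the helper reports $\mathsf A$ or $\mathsf H_J$, set $c=1$ and sell $S_{P,\ell}=1$ for $\sigma$ to each source player $P$ with first label $\ell$. For $\mathsf A$, set $\xi=\chi$. For $\mathsf H_J$, set every $\xi_{J'}=1$ and $a_J=1$.

When he reports $\mathsf B$, set $b=1$ and $\xi=\chi$, and use the following 0/1 signals.

- $X_{k,J}=1$ if both label registers $k$ store the same label, of color $J$.
- For $k\le L$, $Y_{k,J}=1$ if both word registers $(k,J)$ store the same nonzero number.
- $Z_{k,J}=1$ if the leader's position $k$ is some $(i,\ell)$ with $\ell$ of color $J$, and the follower stores $W_k(i,\ell)$.
- $V_{k,J}=1$ if the leader's position $k$ is some $(i,\ell)$ with $\ell$ of color $J$, and the follower's label $k+1$ is $\ell$.

Set $Y_{L+1,J}=X_{L+1,J}$ and $c=1-\max_JY_{L+1,J}$. The register coordinates are specified below.

**Feasibility.** Constraints (7) and the first constraint of (8) are immediate. Every type has three properties:

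- If it stores label $(J,y)$ at level $k\le L$, then its word register $(k,J)$ stores $y$.
- If it stores $W_k(i,\ell)$, then it stores label $\ell$ at level $k+1$ and, if it leads round $k$, position $(i,\ell)$.
- If it stores position $(i,\ell)$ in round $k$ with $\ell\ne0$, then it stores label $\ell$ at level $k+1$.

These give the rest of (8). If the right side of (9) is positive, the players' word registers agree on at least 30 nonzero entries in the line of $J$. Both then store the same complete word $W_k(i,\ell)$, and $\ell$ has color $J$. So $Z_{k,J}=1$.

**The helper.** Types $\mathsf A$ and $\mathsf B$ pay their full value. Type $\mathsf H_J$ pays its full value minus $\chi_J/2$, which is exactly the utility it would get from reporting $\mathsf A$ or $\mathsf B$. All other misreports give nonpositive utility.

**The players.** Truthfulness is immediate unless the helper reports $\mathsf B$. In that case, fix the other player's report. Apart from $Y_{L+1}$, the signals that $P$ values are paired with his registers as follows:

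- $X_1$ with label 1, and $Y_{k,J}$ with word register $(k,J)$;
- if he leads round $k$, $Z_k$ with position $k$ and $X_{k+1}$ with label $k+1$;
- if he follows in round $k$, $V_k$ with label $k+1$.

For each register, at most one paired signal can be nonzero as $P$'s report varies. That signal equals 1 exactly when the register stores one particular number $n^*$. His value $h$ for it is at most half the register's unit $\mu$.

According as the reported number is below, equal to or above $n^*$, set the register coordinate to $0$, $1/2$ or $1$, and charge $0$, $n^*\mu/2$ or $n^*\mu$. If his true value for the register is $n^*\mu+\Delta$, these three options give utilities
$$0,\qquad h+\Delta/2,\qquad\Delta.$$
Either $\Delta=0$ or $|\Delta|\ge\mu\ge2h$, so the truthful option is best. Registers with no active signal are set to 0.

Utility adds over registers. Only the free signals $Y_{L+1,J}$ can create regret, and at most one of them is on. By (6), the regret is at most $K_{L+1}^4\rho_{P,L+1}\le1/K_{L+1}\le\varepsilon$.

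**Revenue.** The terms in $\chi$ cancel in the helper's expected payment. The total revenue is $\mathcal W-\frac\sigma3\Pr[c=0\mid\mathsf B]$. The event $c=0$ requires two independent seeds to have the same last label, which has probability at most $1/K_{L+1}$. ∎

### 4.4 Relaxed mechanisms earn less

Fix a relaxed mechanism. For a pair of player types, let $b,c,\xi^{\mathsf B}$ denote the helper's copies when he reports $\mathsf B$, and $\xi^{\mathsf A}$ his copy when he reports $\mathsf A$. Define two nonnegative functions of the pair:
$$\Phi=\frac{1-b}2+\frac1{4d^2}\sum_J|\xi_J^{\mathsf A}-\xi_J^{\mathsf B}|,\qquad\Psi=(1-c)+\sum_J\chi_J(1-\xi_J^{\mathsf A}).$$
The expectations $\mathbb E\Phi$, $\mathbb E\Psi$ and $\mathbb Ee$ always refer to the independent type distributions.

**Lemma 9.** The revenue is at most $\mathcal W+2\rho-\frac13\mathbb E[\Phi+\sigma\Psi]+O(\mathbb Ee)$.

*Proof.* Type $\mathsf H_J$ has value at most $7/4+\sigma+e_3$. Its utility is at least $\frac12\max(\xi_J^{\mathsf A},\xi_J^{\mathsf B})$. Using IR for $\mathsf A$ and $\mathsf B$, three times the helper's average payment is at most
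$$\tfrac{11}4+3\sigma+e_3-(1-b)-\sigma(1-c)-\frac1{4d^2}\sum_J|\xi_J^{\mathsf A}-\xi_J^{\mathsf B}|.$$
A player pays at most $\rho$, plus $\sigma S_{P,\ell}$ if he is a source with first label $\ell$. By (7), under report $\mathsf B$ the players' $S$-terms total at most $2\sigma(1-b)+O(e)\le(1-b)/2+O(e)$. Under report $\mathsf A$ with a match in color $J$, they total at most $2\sigma-\sigma(1-\xi_J^{\mathsf A})+O(e)$. In all other cases, bound each by $\sigma$. Summing gives the claim. ∎

**Lemma 10.** There is $Q=d^{O(1)}$, with $Q\ge1$ and independent of $\rho$, $\sigma$ and the mechanism, such that
$$\tfrac12\le Q\,\mathbb E\Psi+Q\,\frac\sigma\rho\,\mathbb E[\Phi+e].$$

*Proof.* Fix the helper's report at $\mathsf B$ and give both players the *same* random seed. Start with their source types. Change player 1 to his full type, then player 2, and then make all moves in order. We follow the expected value of the current signal along this sequence of profiles, starting with $X_{1,J_1}$.

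**Controlling the errors.** At each step, each player's marginal law is at most $O(L)$ times his type distribution. The error $e_1$ depends only on player 2 and the helper, and $e_2$ only on player 1 and the helper. So $e_1+e_2$ has expectation $O(L)\,\mathbb Ee$ at each step. All applications of (8) and (9) to the players' copies, and all switches between those copies, therefore incur total error $O(L^2)\,\mathbb Ee$.

The first two profiles and the last profile have laws at most $d^{O(1)}$ times the *product* of the players' distributions. For the first two, this holds because player 2 is a source, and every source type has probability $d^{-O(1)}$. For the last, each player's type depends only on the $i_k$ of the rounds he leads, so the two types are independent. At these three profiles we may therefore also bound $\Phi$, $\Psi$ and $e_3$ by $d^{O(1)}$ times their expectations.

**The start.** The source types match in color $J_1$. By (8),
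$$X_{1,J_1}\ge1-\Psi-4d^2\Phi-O(e).$$
When $P$ changes from source to full, his value for this signal rises by $h_0=\rho d^{-50}/2$. His value for $S_{P,\ell_1}$ falls by $\sigma$, and his other values change by at most $\rho d^{-95}$ in total. Before the change, (7) gives $S_{P,\ell_1}\le2\Phi+O(e)$. By monotonicity (1), the signal falls by at most
$$2/d+(\sigma/h_0)(2\Phi+O(e)).$$

**Moves 1 to 4.** Write $K=K_k$. An erased label has value at most $K^3\rho_{P,k}$. An erased word has total value at most $K^6\rho_{P,k}$. In each case this is at most $2/K$ times the height. By (1), the listed signal falls by at most $2/d$.

**Passing between signals.** Constraints (8) pass from each signal to the next, except between moves 2 and 3. After move 2 of round $k\le L$, neither type depends on $j_k$. Given the rest of the seed, $J_k$ is uniform on the line of $J_{k+1}$. So (9) passes from $Y_{k,J_k}$ to $Z_{k,J_{k+1}}$ with expected loss at most $29/d$.

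**Move 5.** Condition on the whole seed except $i_k$. The follower's type no longer depends on $i_k$, and the leader's depends on it only through position $k$. Let $o_i$ and $n_i$ be the leader's types before and after the move when $i_k=i$. Write $z$ and $y$ for his copies of the signal and of the position coordinate, and $h$ for the height.

From $o_i$ to $n_i$, his value for $z$ rises by $h$, and his value for $y$ falls by some $\mu\in(0,K^{11}\rho_{P,k}]$. From $o_i$ to $n_{i+1}$, his value for $z$ rises by $h$, and his value for $y$ rises by some $\nu>0$. Neither $\mu$ nor $\nu$ depends on $i$. By (1),
$$\frac h\mu\big(z(o_i)-z(n_i)\big)\le y(o_i)-y(n_i),\qquad \frac h\nu\big(z(o_i)-z(n_{i+1})\big)\le y(n_{i+1})-y(o_i).$$
Put $\Delta=\sum_i(z(o_i)-z(n_i))$. Sum the first inequality over all $i$ and the second over $i<N_k-1$. The right sides telescope, giving
$$\frac h\mu\Delta+\frac h\nu(\Delta-1)\le1.$$
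Hence $\Delta\le\max(1,\mu/h)\le2K^{27}$. The expected loss is $\Delta/N_k\le2/K\le2/d$.

**The end.** At the last profile, (7) gives $Y_{L+1,J_{L+1}}\le\Psi+O(e)$.

The numerical losses total at most $(2(5L+4)+29L)/d\le1/2$. Collecting the remaining terms proves the lemma. ∎

**Completing the proof of Theorem 3.** Choose $\sigma=1/(100Q)$ and $\rho=\sigma^2$. Multiplying Lemma 10 by $\sigma/Q$ gives
$$\mathbb E[\Phi+\sigma\Psi+e]\ge50\rho.$$
By Lemma 9, every relaxed mechanism earns at most $\mathcal W-14\rho+O(\mathbb Ee)$.

Since $K_{L+1}$ is doubly exponential in $L$, the mechanism of Lemma 8 earns at least $\mathcal W-\rho$ for large $L$. Lemma 7 therefore applies with $\gamma=\rho=d^{-O(1)}$, $\Lambda=O(1)$ and $G=d^{O(1)}$. As $d=\Theta(\log\log(1/\varepsilon))$, Theorem 3 follows. ∎

## 5. What remains open

We have not determined the exponent of $\log\log(1/\varepsilon)$. For fixed $n,m\ge2$, the worst-case loss lies between $\Omega(1/\log(1/\varepsilon))$ and $O(1/\sqrt{\log\log(1/\varepsilon)})$. Theorem 3 uses a slowly growing number of items, with values correlated within each bidder. Theorem 1 gives vanishing rather than zero welfare loss, and we make no claim about its running time.
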